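\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,bbm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbbm 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\qed}{\hfill$\Box$}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{One-stable fluctuations of the extremal process and the critical chaos of log-correlated Gaussian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
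\maketitle

\begin{abstract}
We count the points of a log-correlated Gaussian field of variance $2t$, in any dimension, that lie at depth $n$ below the maximum. For all depths $1\ll n\lesssim\sqrt t$, we show that after an explicit centering this count converges to a $1$-stable noise directed by the critical chaos. In particular, the theorem of Mytnik, Roquejoffre and Ryzhik on the extremal process of branching Brownian motion holds for the two-dimensional discrete Gaussian free field. The finite-time statement is new even for branching Brownian motion. The same noise governs the rate of convergence to critical Gaussian multiplicative chaos. The derivative martingale has $1$-stable fluctuations, and the Seneta--Heyde approximation has Cauchy fluctuations whose parameters depend neither on the field nor on the mollifier.
\end{abstract}

\section{Introduction}

\subsection*{Stable fluctuations in branching Brownian motion}

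Consider a binary branching Brownian motion (BBM) with branching rate one, whose particles $x_k(t)$ have variance $2t$. Its maximum is close to
\[
m(t)=2t-\tfrac32\log t,
\]
and the point process $\sum_k\delta_{m(t)-x_k(t)}$ converges in law to an extremal process $\cX$ \cite{ABBS,ABK}. The number of points of $\cX$ in $(-\infty,n]$ is asymptotic to a multiple of $Zne^n$, where $Z$ is the limit of the derivative martingale of \cite{LS}. This was predicted in \cite{BD} and proved in \cite{CHL}.

Mytnik, Roquejoffre and Ryzhik \cite{MRR} found the next terms. For a bounded function $\phi$ that vanishes near $+\infty$, put
\begin{equation}\label{cbar}
\bar c=\frac1{\sqrt{4\pi}}\int e^y\phi(y)\,dy,\qquad \bar c_1=\frac1{\sqrt{4\pi}}\int ye^y\phi(y)\,dy .
\end{equation}
From the Bramson shift for the Fisher--KPP equation with small data, they deduced that for continuous $\phi$
\begin{equation}\label{mrr}
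e^{-n}\cX(\phi(\cdot-n))-\bar c\,(n+2\log n)Z\ \Rightarrow\ \bar c\,(R_Z+m_1Z)+\bar c_1Z\qquad\text{as }n\to\infty .
\end{equation}
Here $R$ is an independent spectrally positive $1$-stable process and $m_1$ is a constant. Maillard and Pain \cite{MP1,MP2}, confirming predictions of \cite{MM}, found $1$-stable fluctuations and a logarithmic correction for the derivative martingale and for smooth statistics at depth $\sqrt t$. See \cite{BIM,HRS} for branching random walks and \cite{CP} for additive martingale limits.

These results leave two questions. The first is whether they are universal. BBM is the basic model for log-correlated fields, such as the planar Gaussian free field. These fields have neither a branching property nor an associated PDE, and all the proofs above use one or the other. Universality is suggested in \cite{MP1}. It is explicitly predicted for log-correlated fields by Hartung, Louidor and Wu \cite{HLW}, who gave a probabilistic proof of (\ref{mrr}) with an implicit centering.

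The second question is what happens between the two regimes. In (\ref{mrr}) time is sent to infinity first, while \cite{MP2} works at depth $\sqrt t$. Maillard and Pain \cite[Section 1.2]{MP2} expect relative fluctuations of order $1/n$ at depths $n=t^\alpha$ with $\alpha<1/2$. The relation between the two logarithmic corrections is left open in \cite{MRR}. We answer both questions.

\subsection*{Log-correlated Gaussian fields}

We normalize the fields so that their constants match those of BBM. Let $\Lambda\subset\R^d$ be a finite union of closed cubes. For each value of a large parameter $t$ we are given a horizon $T\in[t,\infty]$ and a continuous Gaussian field $X_s(x)$, $0\le s\le T$, with filtration $\cF_s$. The point $x$ ranges either over $\Lambda$ with Lebesgue measure, or over $\Lambda\cap\eps\Z^d$ with mass $\eps^d$ per site, where $\eps\le C_0e^{-T/d}$. In both cases we write $\Lambda$ and $dx$. The field $X_s-X_0$ is centered and independent of $X_0$, with covariance $2\int_0^{s\wedge s'}q_u(x,y)\,du$, where the kernels $q_u$ are positive semidefinite.

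We call the field \emph{admissible} if the following hold, with $C_0$ and $\beta\in(0,1]$ independent of $t$.
\begin{itemize}
\item[(A1)] $q_s(x,x)=1$, and $q_s(x,y)=0$ when $|x-y|\ge r_s:=C_0e^{-s/d}$.
\item[(A2)] $1-q_s(x,y)\le C_0(e^{s/d}|x-y|)^{2\beta}$, $\ \E X_0(x)^2\le C_0$, and $\E(X_0(x)-X_0(y))^2\le C_0|x-y|^{2\beta}$.
\item[(A3)] There is a continuous function $q$, the \emph{seed}, such that $\sup_{x,y}|q_s(x,y)-q(e^{s/d}(x-y))|\to0$ as $\min(s,T-s)\to\infty$.
\end{itemize}
The first example is the $\star$-scale invariant field, for which $q_s(x,y)=q(e^{s/d}(x-y))$, $X_0=0$ and $T=\infty$. We check in the Appendix that the discrete Gaussian free field and mollified continuum fields are also admissible.

Define
\[
B_s=2s-X_s,\qquad W_s(dx)=e^{X_s(x)-s}dx,\qquad D_s=B_sW_s,\qquad Z_t=D_t-\tfrac12(\log t)W_t .
\]
Thus $W_s$ is the critical additive martingale and $D_s$ is the derivative martingale. If $T=\infty$ and the field does not depend on $t$, then $D_t$ and $Z_t$ converge to the critical chaos $Z$ \cite{DRSV1}. In general the measures $Z_t$ are tight and their limit points are non-negative (Lemma~\ref{lem:Z}). We let $t\to\infty$ along any sequence on which $Z_t\Rightarrow Z$. Every convergence in law below holds jointly with this one, and jointly for finitely many test functions. The letter $f$ denotes a continuous function on $\Lambda$.

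Our limits are integrals against one noise. For a constant $\kappa$ and for $v\ge0$, set
\begin{equation}\label{Psi}
\Psi(\lambda)=-\frac\pi2|\lambda|-i\lambda\log|\lambda|+i\kappa\lambda,\qquad
J_v(du)=\frac{\one(vu<1)\,du}{\sqrt{4\pi}\,(1-vu)^{3/2}} .
\end{equation}
Given $Z$, let $\cS_v$ be the spectrally positive $1$-stable noise on $\R\times\Lambda$ with
\[
\E\big[e^{i\cS_v(F)}\,\big|\,Z\big]=\exp\iint\Psi(F(u,x))\,J_v(du)Z(dx).
\]

\subsection*{Fluctuations of the level sets near the maximum}

For a bounded measurable $\phi$ that vanishes near $+\infty$, let
\[
\cX_{t,n}(f,\phi)=e^t\int f(x)\,\phi\big(m(t)-X_t(x)-n\big)\,dx .
\]

\begin{thm}\label{thm:level}
Let $X$ be admissible. There is a constant $\kappa$, depending only on the seed, with the following property. Let $n=n(t)\to\infty$ with $n^2/t\to v\in[0,\infty)$, and put $\hat n=n+2\log n$. Then
\begin{multline}\label{main}
e^{-n}\cX_{t,n}(f,\phi)-\bar c\,\hat n\,e^{-\hat n^2/4t}Z_t(f)\\
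\Rightarrow\ \bar c\,\cS_v(g_v\otimes f)+e^{-v/4}\Big(\bar c_1\big(1-\tfrac v2\big)+\bar c\sqrt{v/\pi}\,\log v\Big)Z(f),
\end{multline}
where $g_v(u)=\big(u^{-3/2}e^{-1/4u}-v^{3/2}e^{-v/4}\big)\one(0<u<1/v)$, and $\sqrt v\log v=0$ at $v=0$.

The same holds for BBM, with $f$ constant and with $e^sdx$ replaced by the counting measure on the particles at time $s$. In that case $\kappa=k_0$, where $(y+k_0)e^{-y}$ is the tail of the minimal Fisher--KPP wave.
\end{thm}

The limit simplifies when $n\ll\sqrt t$. The function $g_0/\sqrt{4\pi}$ is the density of $1/(4Y)$, where $Y$ has the Gamma$(1/2)$ law. Hence $\int g_0\log g_0\,dJ_0=-\frac32\gamma_E-\frac12$, where $\gamma_E$ is Euler's constant, and the right side of (\ref{main}) becomes
\begin{equation}\label{v0}
\bar c\,\big(\cR_Z(f)+m_1Z(f)\big)+\bar c_1Z(f),\qquad m_1=\kappa+\tfrac32\gamma_E+\tfrac12 .
\end{equation}
Here $\cR_Z$ is the $1$-stable noise on $\Lambda$ with $\E[e^{-\cR_Z(f)}|Z]=\exp\int f\log f\,dZ$ for $f\ge0$. This is a spatial form of (\ref{mrr}). For BBM the value of $m_1$ agrees with that of \cite{MRR}, whose constant $g_\infty$ equals $\gamma_E$.

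\subsection*{The extremal process of the discrete Gaussian free field}

Let $h^N$ be the Gaussian free field on $(0,N)^2\cap\Z^2$, whose covariance is the Green function of simple random walk killed on leaving the square. Theorem~\ref{thm:level} applies to it at finite $N$, away from the boundary. Biskup and Louidor \cite{BL} proved that
\begin{equation}\label{BL}
\cX^N=\sum_x\delta_{(x/N,\ m(2\log N)-\sqrt{2\pi}\,h^N_x)}\ \Rightarrow\ \cX=\sum_{i,j}\delta_{(x_i,\ y_i+y_{ij})} .
\end{equation}
Here the $(x_i,y_i)$ form a Poisson process of intensity $\tilde Z(dx)e^ydy$, conditionally on a finite random measure $\tilde Z$ that charges every open set. The clusters $(y_{ij})_j\subset[0,\infty)$ are i.i.d.\ and independent of the rest. Exponential bounds on the level sets go back to \cite{DZ}, and the first-order behavior at depth $\sqrt{\log N}$ is described in \cite{BGL}.

\begin{thm}\label{thm:dgff}
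There are constants $c_*>0$ and $m_1\in\R$ such that, with $Z=c_*\tilde Z$, as $n\to\infty$,
\[
e^{-n}\cX\big(f\otimes\phi(\cdot-n)\big)-\bar c\,(n+2\log n)Z(f)\ \Rightarrow\ \bar c\,\big(\cR_Z(f)+m_1Z(f)\big)+\bar c_1Z(f).
\]
This holds jointly with $Z$, for all $f\in C_c((0,1)^2)$ and all bounded piecewise continuous $\phi$ that vanish near $+\infty$.
\end{thm}

\subsection*{The rate of convergence to the critical chaos}

The critical chaos can be constructed from the derivative martingale or by the Seneta--Heyde normalization \cite{DRSV1,DRSV2,JSW,La}; see the survey \cite{Po}. The recent papers \cite{CCFG,Wo} prove limit theorems for the Fourier coefficients and power variations of the limiting measure. We determine the error in the two constructions.

\begin{thm}\label{thm:chaos}
Let $X$ be admissible and independent of $t$, with $T=\infty$. Then, with the same $\kappa$,
\begin{align}
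\sqrt t\,\Big(Z-D_t+\frac{\log t}{2\sqrt{\pi t}}Z\Big)(f)&\ \Rightarrow\ \cS_1\big(\one_{(-\infty,0)}\otimes f\big),\label{der}\\
\sqrt t\,\big(\sqrt{\pi t}\,W_t-Z\big)(f)&\ \Rightarrow\ \mathcal C_Z(f):=\cS_1\big((u^{-1/2}\one_{u>0}-1)\otimes f\big).\label{sh}
\end{align}
The second limit is a Cauchy noise that does not involve $\kappa$:
\begin{equation}\label{cauchy}
\E\big[e^{i\mathcal C_Z(f)}\,\big|\,Z\big]=\exp\int\Big(-\sqrt\pi\,|f|+i\frac{\log2}{\sqrt\pi}f\Big)dZ .
\end{equation}
\end{thm}

For BBM, (\ref{der}) and (\ref{sh}) are theorems of \cite{MP1,MP2}.\footnote{The Cauchy drift is printed with the opposite sign in the corresponding corollary of \cite{MP2}. Evaluating the stable integral in the main theorem of that paper gives the sign in (\ref{cauchy}).}

The second statement does not depend on how the field is regularized. Let $h$ be a centered Gaussian field with covariance $-\log|x-y|+g(x,y)$. Assume that, near $\Lambda$, it is the sum of a H\"older continuous Gaussian field and an independent field with covariance
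\begin{equation}\label{almost}
\int_0^\infty k(e^u(x-y))(1-e^{-\alpha u})\,du ,
\end{equation}
where $\alpha>0$ and $k$ is a compactly supported H\"older covariance with $k(0)=1$. If $g\in H^{p}_{\rm loc}$ for some $p>d$, such a decomposition exists near every point \cite[Theorem B]{JSW}. It exists on every compact set if the field is also non-degenerate in the sense of \cite{AJJ}, as the planar Gaussian free field is.

\begin{thm}\label{thm:moll}
Let $\varrho$ be a smooth compactly supported probability density, $\varrho_\eps=\eps^{-d}\varrho(\cdot/\eps)$, and $h_\eps=h*\varrho_\eps$. Put $t_\eps=d\log\eps^{-1}$ and
\[
\mu_\eps(dx)=\sqrt{\pi t_\eps}\,\exp\big(\sqrt{2d}\,h_\eps(x)-d\Var h_\eps(x)\big)\,dx .
\]
Let $\mu=\lim_{\eps\to0}\mu_\eps$ be the critical chaos. Then $\sqrt{t_\eps}\,(\mu_\eps-\mu)(f)\Rightarrow\mathcal C_\mu(f)$, jointly with $\mu$.
\end{thm}

\subsection*{The mechanism behind the results}

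Fluctuations on a time scale $\sigma$ come from the few places where $B_s$ descends to the level
\begin{equation}\label{a}
a=\tfrac32\log t-\log\sigma .
\end{equation}
For $\sigma=t$ this is the level $\frac12\log t$ identified in \cite{MP1}. For $\sigma=n^2$ it lies $2\log n$ beyond the maximum. The two logarithmic corrections therefore have the same origin. As in \cite{MP2}, each observable is then an integral against a single noise. We obtain this from an $L^2$ bound, in the spirit of the truncated second moments of \cite{DRSV2,La}.

The main difficulty is to identify the noise without a branching property. We kill the points that reach the level $a-K$ and show that the killed process has an infinitely divisible limit. This uses a differential equation for the characteristic function, as in Stein's method for dependent fields \cite{Bo}. We never compute that limit. Its dependence on $K$ is an exact rescaling, and this forces the law (\ref{Psi}) as $K\to\infty$. No tail asymptotics of the chaos are needed. The constant $\kappa$, like $k_0$, is not explicit.

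Section~\ref{sec:main} derives the theorems from two propositions, which are proved in Sections~\ref{sec:lin} and~\ref{sec:stable}. The auxiliary lemmas are proved in Section~\ref{sec:aux}. Section~\ref{sec:bbm} treats BBM, and the Appendix checks admissibility of the examples. Constants $C$ and $c$ never depend on $t$. For random quantities, $o(1)$ is meant in probability.

\section{The proof of the main theorems}\label{sec:main}

\subsection*{Barriers and two propositions}

Let $\sigma=\sigma(t)\to\infty$ with $\sigma/t\to v\in[0,\infty)$, and define $a$ by (\ref{a}). Throughout, $s$ and $u$ are related by $s=t-\sigma u$. A value of $u$ is \emph{allowed} if $0\le u<1/v$, or if $u<0$, $v>0$ and $T=\infty$. A \emph{window} is a time interval whose endpoints correspond to two fixed allowed values. For a function $V(s,z)$ we write
\[
\av V_s=e^a\int f(x)\,V(s,B_s(x)-a)\,W_s(dx),\qquad S_s(f)=\av z_s .
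\]
We call $V$ \emph{caloric} if it has polynomial growth in $z$ and $\partial_sV+\partial_z^2V=0$. Its terminal values need only be measurable. All Brownian motions have variance $2s$. We denote the heat kernel by $G_r$, and we write
\[
p_r(y)=-2G_r'(y)=\frac{y}{\sqrt{4\pi}\,r^{3/2}}e^{-y^2/4r}
\]
for the density at time $r$ of the hitting time of $0$ from $y$.

A \emph{barrier} is a continuous non-decreasing function $\ell$ on $[0,T']$, $T'\le T$, such that
\[
\ell(0)=0,\qquad \ell(s)-\ell(s')\le C\log(2+s-s')\ \text{ for }s'\le s,\qquad\int_0^{T'}\frac{e^{\ell(s)}ds}{(1+s)^{3/2}}\le C .
\]
For $K\ge0$, let $\tau_x=\inf\{s:B_s(x)\le\ell(s)-K\}$. Let $\cG_K$ be the event that no point reaches $\ell-K$ by time $T'$. Put $\rho(s)=s^{-1/2}(1+s)^{-1}$.

\begin{lemma}\label{lem:bar}
We have $\P(\cG_K^c)\le C(1+K)e^{-K}$, and for $F\ge0$
\begin{equation}\label{first}
\E\big[F(B_s(x))e^{X_s(x)-s};\tau_x>s\big]\le C(1+K)\rho(s)\int_0^\infty(1+y)F(\ell(s)-K+y)\,dy .
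\end{equation}
If $V$ is caloric on $[s',s'']\subset[0,T']$, then
\begin{equation}\label{second}
\E\big[(\av V_{s''}-\av V_{s'})^2;\cG_K\big]\le C_K\int_{s'}^{s''}e^{2a-\ell(s)}\rho(s)\int_\R(V^2+V_z^2)\,e^{-|z+a-\ell(s)|/2}\,dz\,ds .
\end{equation}
In (\ref{second}), $a$ may be any real number and $f$ any bounded $\cF_{s'}$-measurable function.
\end{lemma}

\begin{lemma}\label{lem:Z}
The masses $\sqrt sW_s(\Lambda)$ and $|D_s|(\Lambda)$ are tight, and $D_s(f)-D_{s'}(f)\to0$ in probability as $s,s'\to\infty$, uniformly in $t$. The non-negative measure $Z^\circ=(B_{\sqrt t})_+W_{\sqrt t}$ satisfies $Z^\circ(f)=D_t(f)+o(1)$, and $\P(Z^\circ(\Lambda)>c)>c$ for some $c>0$ and all large $t$.
\end{lemma}

Both lemmas are proved in Section~\ref{sec:aux}. By the second one, $Z_t(f)$, $Z^\circ(f)$ and $e^{-a}S_s(f)$ agree up to $o(1)$ when $s$ is in a window.

Besides $\ell=0$, we use two barriers on $[0,t]$:
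\[
e^{\ell_1(s)}=1+\frac st\,e^a(1+u)^{-3/2},\qquad e^{\ell_2(s)}=1+\frac s{\sqrt{1+t-s}} .
\]
When $v>0$, we extend $\ell_1$ to $[0,T]$ as a constant after time $t$. The three conditions on a barrier are checked directly. On any window we have $|\ell_1-a|\le C$ and $e^a\rho(s)\le C/\sigma$. There, Lemma~\ref{lem:bar} with $\ell_1$ gives
\begin{align}
\E\big[|\av V_s|;\cG_K\big]&\le\frac{C_K}\sigma\int_{-C_K}^\infty(1+|z|)\,|V(s,z)|\,dz\quad\text{for any }V,\label{W1}\\
\E\big[(\av V_{s''}-\av V_{s'})^2;\cG_K\big]&\le\frac{C_K}\sigma\int_{s'}^{s''}\!\!\int_\R(V^2+V_z^2)e^{-|z|/2}\,dz\,ds\quad\text{for caloric }V.\label{W2}
\end{align}
Since $\P(\cG_K^c)\to0$, a quantity that is small on each $\cG_K$ is small in probability.

The first proposition identifies the noise.

\begin{prop}\label{prop:stable}
There is a constant $\kappa$, depending only on the seed, such that the following holds. For allowed values $u_0>\dots>u_p$, the corresponding times $s_j$, and continuous $f_1,\dots,f_p$,
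\[
\big(S_{s_j}(f_j)-S_{s_{j-1}}(f_j)\big)_{j\le p}\ \Rightarrow\ \big(\cS_v(\one_{(u_j,u_{j-1})}\otimes f_j)\big)_{j\le p}.
\]
\end{prop}

The second one expresses other observables in terms of $S$.

\begin{prop}\label{prop:lin}
Let $u_*$ be allowed and $s_*=t-\sigma u_*$. Let $U$, which may depend on $t$, be caloric on $[0,s_*]$ and odd in $z$, with
\begin{equation}\label{third}
|\partial_z^3U(s,z)|\le C\sigma^{-1}(1+|u|)^{-5/2}.
\end{equation}
Put $w(s)=\partial_zU(s,0)$. Then $Y=\av U_{s_*}-w(0)S_{s_*}(f)$ is tight.

Suppose also that $w(t-\sigma u)-w(0)\to g(u)$ for $u_*\le u<1/v$. For a uniform partition $u_0>\dots>u_p=u_*$, we then have
\begin{equation}\label{riemann}
Y-\sum_{j=1}^pg(u_j)\big(S_{s_j}(f)-S_{s_{j-1}}(f)\big)\to0
\end{equation}
in probability, as $t\to\infty$, then $p\to\infty$, then $u_0\uparrow1/v$. Consequently $Y\Rightarrow\cS_v(g\one_{u>u_*}\otimes f)$, jointly with the convergence in Proposition~\ref{prop:stable}.
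\end{prop}

\subsection*{Proof of Theorem~\ref{thm:chaos}}

Take $\sigma=t$, so that $e^a=\sqrt t$ and $S_t=\sqrt tZ_t$. We first show that for every admissible field, whatever its horizon,
\begin{equation}\label{shfinite}
\sqrt t\,(\sqrt{\pi t}\,W_t-Z_t)(f)\Rightarrow\cS_1\big((u^{-1/2}-1)\one_{(0,1)}\otimes f\big).
\end{equation}
Write $r=t-s$ and let $U=\sqrt{\pi t}\,\erf(z/2\sqrt{1+r})$, so that $w(s)=\sqrt{t/(1+r)}$. On the event $\cG_K$ for $\ell_2$, we have $B_t-a\ge\frac12\log t-K$ everywhere. Hence the left side of (\ref{shfinite}) is $\av V_t+o(1)$, where $V=U-w(0)z$.

Proposition~\ref{prop:lin} applies with any $u_*=\delta\in(0,1/2)$, and $g=u^{-1/2}-1$. For the remaining times we have $|V|+|V_z|\le C(1+|z|)w(s)$. By (\ref{second}) with $\ell_2$,
\[
\E\big[(\av V_t-\av V_{t-\delta t})^2;\cG_K\big]\le\frac{C_K}{\sqrt t}\int_0^{\delta t}\log^2\Big(2+\frac t{1+r}\Big)\frac{dr}{\sqrt{1+r}}\le C_K\delta^{1/4}.
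\]
Letting $\delta\to0$ gives (\ref{shfinite}).

Now let $T=\infty$. By Lemma~\ref{lem:Z}, $S_s(f)\to\sqrt tZ(f)$ as $s\to\infty$. By (\ref{second}) with $\ell_1$, the increment of $S_s(f)$ over $[At,\infty)$ has second moment at most $C_KA^{-1/2}$ on $\cG_K$. Proposition~\ref{prop:stable} therefore gives
\[
\sqrt t\,(Z-Z_t)(f)\Rightarrow\cS_1(\one_{(-\infty,0)}\otimes f),
\]
jointly with (\ref{shfinite}). Subtracting proves (\ref{sh}). In turn, (\ref{sh}) allows us to replace $W_t$ by $Z/\sqrt{\pi t}$ in the definition of $Z_t$, which proves (\ref{der}).

Finally, let $g=u^{-1/2}-1$ on $(0,1)$. The substitution $g=2y^2/(1-y^2)$ turns $g\,(1-u)^{-3/2}du$ into $2\,dy$ on $(0,1)$. Thus
\[
\int_0^1g\,dJ_1=\frac1{\sqrt\pi}=J_1((-\infty,0)),\qquad\int_0^1g\log g\,dJ_1=-\frac{\log2}{\sqrt\pi},
\]
and (\ref{cauchy}) follows.\qed

\subsection*{Proof of Theorem~\ref{thm:level}}

Take $\sigma=n^2$ and $\psi(y)=e^y\phi(y)$. Since $e^tdx=e^{B_t}W_t(dx)$, we have
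\[
e^{-n}\cX_{t,n}(f,\phi)=\av{\sigma\psi(z-\hat n)}_t .
\]
By (\ref{W1}), the region $z<n/2$ contributes $o(1)$. On $\cG_K$ no point has $B_t-a<-n/2$ when $t$ is large. The right side is therefore $\av U_t+o(1)$, where
\[
U(s,z)=\sigma\int_{n/2}^\infty\psi(y-\hat n)\big[G_{t-s}(z-y)-G_{t-s}(z+y)\big]dy .
\]
The integrand vanishes for $y>2n$. Since $|G_r^{(4)}|\le Cr^{-5/2}$, condition (\ref{third}) holds for any small $u_*=\delta>0$. Moreover,
\[
w(s)=\sigma\int_{n/2}^\infty\psi(y-\hat n)\,p_{t-s}(y)\,dy,
\]
so that $w(t-\sigma u)-w(0)\to\bar c\,g_v(u)$.

Consider the last interval $[t-\delta\sigma,t]$. For $|z|\le n/4$ we have $|U_z|\le C$, because $\sup_r|G_r'(y)|\le Cy^{-2}$. The energy identity for the heat equation gives $\iint(U^2+U_z^2)\,dz\,ds\le C\sigma^3$. By (\ref{W2}), the increment of $\av{U-w(0)z}_s$ over this interval has second moment at most $C_K(\delta+\sigma^2e^{-n/8})$ on $\cG_K$. We apply Proposition~\ref{prop:lin} and let $\delta\to0$, to get
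\[
e^{-n}\cX_{t,n}(f,\phi)-w(0)S_t(f)\Rightarrow\bar c\,\cS_v(g_v\otimes f).
\]
It remains to rewrite the centering. We have $S_t=e^a\big(Z_t+\log(\sigma/t)W_t\big)$, and Taylor's formula gives
\[
e^aw(0)=\bar c\,\hat ne^{-\hat n^2/4t}+\bar c_1(1-v/2)e^{-v/4}+o(1).
\]
By (\ref{shfinite}), $\sqrt{\pi t}\,W_t(f)=Z_t(f)+o(1)$. This proves (\ref{main}).\qed

\subsection*{Proof of Theorem~\ref{thm:dgff}}

Choose $\delta>0$ so that the test functions are supported inside $\Lambda=[2\delta,1-2\delta]^2$. Let $X$ be the admissible field of Lemma~\ref{lem:dgff}, for which $t=2\log N+c_\delta+O(N^{-2})$. Then $e^tdx$ is $e^{c_\delta}(1+O(N^{-2}))$ times the counting measure. Also, $m(t)-X_t$ differs from the second coordinate in (\ref{BL}) by a constant of size $O(1/t)$, which we absorb into $n$. So Theorem~\ref{thm:level}, applied to $e^{-c_\delta}f$, holds for $\cX^N$ and $Z^N=e^{-c_\delta}Z_t$, with $\kappa+c_\delta$ in place of $\kappa$.

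Pass to a subsequence along which $(\cX^N,Z^N)\Rightarrow(\cX,Z)$. The centered maximum is tight \cite{BZ}. Hence, for fixed $n$, $\cX^N(f\otimes\phi(\cdot-n))$ converges in law to $\cX(f\otimes\phi(\cdot-n))$, jointly with $Z^N$. Given $n_j\to\infty$, choose $N_j$ so large that $n_j^3=o(\log N_j)$, and that the joint laws of the centered quantities at depth $n_j$, for $N_j$ and for the limit, are within $1/j$ of each other. Then (\ref{main}) and (\ref{v0}) give the asserted convergence for the pair $(\cX,Z)$.

We now identify $Z$. Let $Y_n=\sqrt{4\pi}\,n^{-1}e^{-n}\cX(\cdot\times(-\infty,n])$. We have shown that $Y_n(f)\to Z(f)$ in probability, so $Z$ is a function of $\cX$. By (\ref{BL}), for $f\ge0$,
\[
\E\big[e^{-Y_n(f)}\big|\tilde Z\big]=\exp\Big(-\int\Phi_n(f)\,d\tilde Z\Big),\qquad\Phi_n(\lambda)=e^nF(\lambda e^{-n}/n),
\]
where $F$ is a fixed increasing concave function with $F(0)=0$. The left side converges to $\E[e^{-Z(f)}|\tilde Z]>0$. Hence the $\Phi_n$ are locally bounded, and any limit point $\Phi$ satisfies $\int\Phi(f)\,d\tilde Z=-\log\E[e^{-Z(f)}|\tilde Z]$. This determines $\Phi$, so $\Phi_n\to\Phi$ locally uniformly on $(0,\infty)$.

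The identity $\Phi_{n+b}(\lambda)=e^b\Phi_n(\lambda e^{-b}n/(n+b))$ shows that $\Phi$ is linear, say $\Phi(\lambda)=c_*\lambda$. Thus $Z=c_*\tilde Z$, and $c_*>0$ by Lemma~\ref{lem:Z}. The constants $c_*$ and $m_1$ are determined by the law of $(\cX,\tilde Z)$, so they do not depend on $\delta$.\qed

\subsection*{Proof of Theorem~\ref{thm:moll}}

Make the change of variables $s=d\int_0^u(1-e^{-\alpha u'})\,du'$ in (\ref{almost}). It shows that, near $\Lambda$, $\sqrt{2d}\,h=X_\infty$ for an admissible field with translation invariant kernels and $T=\infty$. By Lemma~\ref{lem:moll}, $\sqrt{2d}\,h_\eps=X^\eps_t$ for a second admissible field, where $t=t_\eps+O(1)$.

Take $\sigma=t$. The last assertion of that lemma gives $S^\eps_s(f)-S_s(f)=o(1)$ for each fixed $u\in(0,1)$. By (\ref{W2}) this extends to $u=0$. The proof of (\ref{shfinite}) approximates its left side by the sums in (\ref{riemann}), with the same $g$ for both fields. Therefore $t\,(W_t^\eps-W_t)(f)=o(1)$, and (\ref{sh}) holds with $W^\eps_t$ in place of $W_t$. Finally,
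\[
\mu_\eps=(1+O(1/t))\,e^{-\frac12\Var X_0}\sqrt{\pi t}\,W_t^\eps,\qquad \mu=e^{-\frac12\Var X_0}Z .
\]
The exponent in (\ref{cauchy}) is positively homogeneous in $f$, so the theorem follows.\qed

\section{The linear Dirichlet problem}\label{sec:lin}

\subsection*{Proof of Proposition~\ref{prop:lin}}

Put $V=U-w(0)z$. Since $w'(s)=-\partial_z^3U(s,0)$ and $U$ is odd, (\ref{third}) gives
\begin{equation}\label{taylor}
|w'(s)|\le\frac C{\sigma(1+|u|)^{5/2}},\qquad|U-w(s)z|+|U_z-w(s)|\le\frac{C(1+|z|)^3}{\sigma(1+|u|)^{5/2}} .
\end{equation}
We first claim that
\begin{equation}\label{early}
\lim_{u_0\uparrow1/v}\ \limsup_{t\to\infty}\ \E\big[\av V_{s_0}^2;\cG_K\big]=0 .
\end{equation}
For $s\le t/2$, (\ref{taylor}) yields
\[
e^a(|V|+|V_z|)\le C\frac{\sqrt\sigma}t\big(s(1+|z|)+(1+|z|)^3\big).
\]
In particular $\av V_0\to0$ in $L^2$. In this range $e^{\ell_1}\asymp1+s\sqrt\sigma/t$, and $|a-\ell_1|$ is bounded both by $C\log t$ and by $C\log(2+t^2/\sigma s)$. Let $\delta\le1/2$, and substitute $y=\sigma s/t^2$. The right side of (\ref{second}) on $[0,\delta t]$ is then at most
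\[
C_K\int_0^{\delta\sigma/t}y^{-1/2}\log^2(2+1/y)\,dy+C_K\frac{\sigma\log^6t}{t^2} .
\]
If $v>0$ this proves (\ref{early}), since $s_0/t\to1-vu_0$.

If $v=0$, the bound tends to zero with $\delta=1/2$. On $[t/2,s_0]$ we have
\[
|V|+|V_z|\le\frac{C(1+|z|)^3}{(1+u)^{3/2}},\qquad e^{2a-\ell_1}\rho\le\frac{C(1+u)^{3/2}}\sigma,\qquad|a-\ell_1|\le C\log(2+u).
\]
This interval contributes at most $C_K\int_{u_0}^\infty(1+u)^{-3/2}\log^6(2+u)\,du$, and (\ref{early}) follows.

Tightness of $Y$ follows from (\ref{early}), together with (\ref{W2}) on the window $[s_0,s_*]$. Next, the function $V-g(u_j)z$ is caloric. By (\ref{taylor}) and (\ref{W2}), the increment of $\av{V-g(u_j)z}_s$ over $[s_{j-1},s_j]$ has second moment at most $C_Kp^{-3}+o(1)$ on $\cG_K$. Summing the $L^2$ norms over $j$ gives (\ref{riemann}).

Finally, $g$ is Lipschitz and $|g(u)|\le C\min((1+|u|)^{-3/2},1-vu)$. So the step functions $\tilde g$ in (\ref{riemann}) satisfy $\int_{u>u_*}|\Psi(g-\tilde g)|\,dJ_v\to0$, and their stable integrals converge in probability. The last assertion now follows from Proposition~\ref{prop:stable}.\qed

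\subsection*{The flux through the level $a$}

The next lemma uses only the tightness part of Proposition~\ref{prop:lin}, which does not rely on Proposition~\ref{prop:stable}. Fix a window $[s_1,s_2]$ and put $J=J_v((u_2,u_1))$. For $z>0$, let $H(z)$ be the probability that a Brownian motion started at $z$ hits $0$ within time $s_2-s_1$. Set $H=0$ on $(-\infty,0]$.

\begin{lemma}\label{lem:flux}
We have $\av1_{s_1}-\av1_{s_2}=\av H_{s_1}+o(1)$. For every constant $b$, we also have $\av{H(\cdot+b)}_{s_1}=JZ^\circ(f)+o(1)$.
\end{lemma}

\noindent{\bf Proof.} Let $V=\erf(z/2\sqrt{1+s_2-s})$. The right side of (\ref{W2}) is $O(\sigma^{-1}\log\sigma)$. By (\ref{W1}), $\av{1-V}_{s_2}=o(1)$ and $\av{1-V}_{s_1}=\av{H(\cdot+b)}_{s_1}+o(1)$. This proves the first claim and reduces the second to $b=0$.

Let $\varphi\in C_c^\infty(0,\infty)$, and let $U$ be the odd caloric function with $U(s_1,z)=\sqrt\sigma\,\varphi(z/\sqrt\sigma)$ for $z>0$. It satisfies (\ref{third}). Dividing the tight quantity $Y$ by $\sqrt\sigma$, we get
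\[
\av{\varphi(z/\sqrt\sigma)}_{s_1}=Z^\circ(f)\,e^a\int_0^\infty\varphi(z/\sqrt\sigma)\,p_{s_1}(z)\,dz+o(1).
\]
By (\ref{W1}) and density, this extends to all $\varphi\in L^1((0,\infty),(1+y)dy)$, and so to $H$. The function $p_s(z)$ solves the Dirichlet heat equation on $z>0$ and has mass $(\pi s)^{-1/2}$. Hence
\[
e^a\int_0^\infty Hp_{s_1}\,dz=e^a\big((\pi s_1)^{-1/2}-(\pi s_2)^{-1/2}\big)\to J .\tag*{$\Box$}
\]

\section{The proof of Proposition~\ref{prop:stable}}\label{sec:stable}

The measure $Z^\circ$ is $\cF_{\sqrt t}$-measurable. By successive conditioning, it suffices to prove for one window that
\begin{equation}\label{goal}
\E_1\big[e^{i(S_{s_2}-S_{s_1})(f)}\big]=\exp\big(JZ^\circ(\Psi\circ f)\big)+o(1),\qquad\text{where }\E_1=\E[\,\cdot\,|\cF_{s_1}].
\end{equation}

\subsection*{The killed process}

Fix $K\ge0$. For $s\in[s_1,s_2]$, define
\[
L_s=B_s-a+K,\qquad\zeta_x=\inf\{s\ge s_1:L_s(x)\le0\},
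\]
\[
\nu_s(dx)=e^{s-L_s(x)}\one(\zeta_x>s)\,dx,\qquad M_s=L_s\nu_s .
\]
We also write $M_s(x)$ for the density of $M_s$. It is a martingale in $s$. Put $M=M_{s_2}$ and $\cJ=H(L_{s_1})\nu_{s_1}$. By Lemma~\ref{lem:flux},
\begin{equation}\label{Jlim}
\cJ(f)=e^{-K}JZ^\circ(f)+o(1).
\end{equation}

Take any $K_0\ge K+\sup_{[s_1,s_2]}|\ell_1-a|$. Let $\cG\in\cF_{s_1}$ be the event that no point reaches $\ell_1-K_0$ by time $s_1$, and write $\|Y\|=\E[|Y|;\cG]$. The probability of $\cG$ is close to one when $K_0$ is large. By (\ref{first}), for $F\ge0$ and $A\subset\Lambda$,
\begin{equation}\label{dens}
\Big\|\int_AF(L_s)\,d\nu_s\Big\|\le\frac{C|A|}\sigma\int_0^\infty(1+z)F(z)\,dz .
\end{equation}

Let $N_x$ be the open ball of radius $r_{s_1}$ around $x$, and put
\[
\Pi=\E_1\int M(N_x)\,M(dx),\qquad\Gamma(\lambda)=\E_1\int f(x)\big(e^{i\lambda M(f\one_{N_x})}-1\big)M(dx).
\]
The following lemma is proved in Section~\ref{sec:local}.

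\begin{lemma}\label{lem:local}
We have $\|\Pi\|\le C$. There is a continuous function $\chi$, depending only on the seed and on $C_0$, such that
\[
\sup_{0\le\lambda\le1}\big\|\Gamma(\lambda)-\cJ\big(f\chi(\lambda f)\big)\big\|\to0 .
\]
Moreover, $\Psi_0(\lambda)=i\int_0^\lambda\chi$ is the exponent of an infinitely divisible law without negative jumps.
\end{lemma}

The essential point is that $\chi$ does not depend on $K$.

\subsection*{An equation for the characteristic function}

Let $\Phi(\lambda)=\E_1e^{i\lambda M(f)}$ for $0\le\lambda\le1$, so that
\[
\Phi'(\lambda)=i\int f(x)\,\E_1\big[M(x)e^{i\lambda M(f)}\big]dx .
\]
Given $\cF_{s_1}$, the restrictions of $M$ to sets at distance at least $r_{s_1}$ are independent. Let $N_x'$ be the ball of radius $2r_{s_1}$ around $x$. Since $M(x)$ is independent of $M$ outside $N_x$, removing $N_x'\setminus N_x$ from the exponent changes the integrand by at most $CM_{s_1}(x)M_{s_1}(N_x')$. The expectation then factorizes as
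\[
\E_1\big[M(x)e^{i\lambda M(f\one_{N_x})}\big]\ \E_1\big[e^{i\lambda M(f\one_{\Lambda\setminus N_x'})}\big],
\]
and the second factor is $\Phi(\lambda)+O(M_{s_1}(N_x'))$. Therefore
\[
\big|\Phi'-i(M_{s_1}(f)+\Gamma)\Phi\big|\le C\int M_{s_1}(N_x')\,M_{s_1}(dx)\le Ce^{-s_1}\int M_{s_1}(x)^2dx=C\int L_{s_1}^2e^{-L_{s_1}}d\nu_{s_1}.
\]
By (\ref{dens}), the right side has norm $O(1/\sigma)$. Since $M_{s_1}(f)$ is real and $|\Gamma|\le C\Pi$ is tight, integrating this inequality gives
\[
e^{-iM_{s_1}(f)}\Phi(1)=\exp\Big(i\int_0^1\Gamma(\lambda)\,d\lambda\Big)+o(1).
\]
With Lemma~\ref{lem:local} and (\ref{Jlim}), we conclude that
\begin{equation}\label{killed}
\E_1\big[e^{i(M_{s_2}-M_{s_1})(f)}\big]=\exp\big(e^{-K}JZ^\circ(\Psi_0\circ f)\big)+o(1).
\end{equation}

\subsection*{Removing the killing}

By Lemma~\ref{lem:bar}, no point is killed in the window, except on an event of probability at most $C(1+K)e^{-K}$. When no point is killed, $S_s(f)=e^KM_s(f)-K\av1_s$. Lemma~\ref{lem:flux} then gives
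\[
(S_{s_2}-S_{s_1})(f)=(M_{s_2}-M_{s_1})(e^Kf)+KJZ^\circ(f)+o(1).
\]
Put $\Psi_K(\lambda)=e^{-K}\Psi_0(e^K\lambda)+iK\lambda$. By (\ref{killed}),
\begin{equation}\label{approx}
\limsup_{t\to\infty}\E\Big|\E_1\big[e^{i(S_{s_2}-S_{s_1})(f)}\big]-\exp\big(JZ^\circ(\Psi_K\circ f)\big)\Big|\le C(1+K)e^{-K},
\end{equation}
where $C$ depends neither on $f$ nor on $K$. To prove (\ref{goal}), it remains to show that $\Psi_K$ converges locally uniformly to a function of the form (\ref{Psi}).

Apply (\ref{approx}) to the $\star$-scale invariant field with the same seed, and to constant $f$. With $Y=JZ(\Lambda)$, we get
\[
\sup_\lambda\E\big|e^{Y\Psi_K(\lambda)}-e^{Y\Psi_{K'}(\lambda)}\big|\to0\qquad\text{as }K,K'\to\infty .
\]
Since $\P(Y>0)>0$, there are $c,\delta>0$ such that $\E|e^{Yw}-e^{Yw'}|\ge c|w-w'|$ whenever $|w|,|w'|\le2\delta$. Fix a large $K_1$, and an interval around $0$ on which $|\Psi_{K_1}|\le\delta$. For $K\ge K_1$, the continuous function $|\Psi_K|$ vanishes at $0$ and cannot take the value $2\delta$ on this interval. Hence $\Psi_K$ is uniformly Cauchy there.

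By the definition of $\Psi_K$,
\[
\Psi_K(e^b\lambda)=e^b\big(\Psi_{K+b}(\lambda)-ib\lambda\big).
\]
So $\Psi_K$ converges locally uniformly on all of $\R$, and its limit satisfies
\begin{equation}\label{scaling}
\Psi(e^b\lambda)=e^b\big(\Psi(\lambda)-ib\lambda\big).
\end{equation}
The limit is again the exponent of an infinitely divisible law without negative jumps. By (\ref{scaling}) and the uniqueness of the L\'evy--Khintchine representation, it has no Gaussian part and its L\'evy measure is $c\,y^{-2}\one_{y>0}\,dy$. Thus
\[
\Psi(\lambda)=-c\Big(\frac\pi2|\lambda|+i\lambda\log|\lambda|\Big)+i\kappa\lambda,
\]
and (\ref{scaling}) forces $c=1$. This proves (\ref{goal}). Since (\ref{goal}) for the $\star$-scale invariant field determines $\kappa$, this constant depends only on the seed.\qed

\section{Proofs of auxiliary lemmas}\label{sec:aux}

Let $\P^x$ be the measure with density $e^{X_s(x)-s}$ on $\cF_s$. Its total mass and the moments of $X_0(x)$ under it are bounded. Under $\P^x$ the field still has independent increments in $s$, and $B_s(y)$ is a Brownian motion with drift $2(1-q_s(x,y))$. In particular $B_s(x)$ has no drift.

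\subsection{The proof of Lemmas~\ref{lem:bar} and~\ref{lem:Z}}

\subsubsection*{The first moment}

For a Brownian motion on $[0,s]$ started at $y\ge0$, the minimum $\mu$ and the time $r$ at which it is attained have joint density $p_r(y-\mu)/\sqrt{\pi(s-r)}$. If the path stays above $-C\log(2+\cdot)$, then either $\mu\ge-1$ or $-C\log(2+r)\le\mu<-1$. For $s\ge1$, this has probability at most
\begin{equation}\label{ballot}
\frac{C(1+y)}{\sqrt s}+C(1+y)\int_0^s\frac{\log^2(2+r)\,dr}{(1+r)^{3/2}\sqrt{s-r}}\le\frac{C(1+y)}{\sqrt s}.
\end{equation}
For $s\le3$, (\ref{first}) follows from $G_s\le Cs^{-1/2}$. For $s\ge3$, cut $[0,s]$ into three equal parts. On the first, $B(x)$ stays above $-K$, which has $\P^x$-measure at most $C(1+K)/\sqrt s$. On the second, the transition density is at most $C/\sqrt s$. On the third, we reverse time and use (\ref{ballot}). The product of these bounds gives (\ref{first}).

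\subsubsection*{The second moment}

By It\^o's formula, $Y_s(x)=V(s,B_s(x)-a)e^{X_s(x)-s}$ satisfies $dY_s=(V-V_z)e^{X_s-s}dX_s$. On $\cG_K$, the process $\av V_s$ coincides with the martingale
\[
e^a\int f(x)\one(\tau_x>s')\,Y_{s\wedge\tau_x}(x)\,dx .
\]
By (A1), $\iint q_s(x,y)g(x)g(y)\,dx\,dy\le Ce^{-s}\int g^2dx$ for every $g$. So the bracket of this martingale grows at a rate at most
\[
Ce^{2a}\int(V-V_z)^2e^{-B_s}\one(\tau_x>s)\,W_s(dx).
\]
Taking expectations and using (\ref{first}) gives (\ref{second}). Measurable terminal values are covered by martingale convergence.

\subsubsection*{Oscillations and the barrier}

For an integer $i\ge1$, put $Y_s=X_s-X_{i-1}$ and
\[
\xi_i(x)=\sup_{i-1\le s\le i}|Y_s(x)|+\sup_{i-1\le s\le i}\ \sup_{0<|y-x|\le r_i}\frac{|Y_s(y)-Y_s(x)|}{(|y-x|/r_i)^{\beta/2}} .
\]
Define $\xi_0$ in the same way with $Y=X_0$. The field and the barrier are frozen after time $T'$. By (A2), chaining and Gaussian concentration, $\E e^{p\xi_i}\le C_p$ for all $p$. The same holds under $\P^x$, by the Cauchy--Schwarz inequality applied to the density of the $i$-th increment. Let
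\[
\Omega_j(x)=\sum_{i=0}^je^{-\beta(j-i)/2d}\xi_i(x).
\]
For $|y-x|\le r_j$ we then have
\begin{equation}\label{osc}
\sup_{s\le j}|B_s(y)-B_s(x)|\le\Omega_j\Big(\frac{|y-x|}{r_j}\Big)^{\beta/2},\qquad\sup_{j-1\le s\le j}|B_s(y)-B_{j-1}(x)|\le2+\Omega_j .
\end{equation}
Let $E_j(z)=\{\tau_x>j-1,\ B_{j-1}(x)\le\ell(j)-K+z\}$. We claim that for $z\ge0$
\begin{equation}\label{decouple}
\E^x\big[e^{\Omega_j};E_j(z+\Omega_j)\big]\le C(1+K)(1+z)^2j^{-3/2}.
\end{equation}
Splitting according to the integer part of $\Omega_j$, it suffices to prove this bound for $\E^x[e^{2\Omega_j};E_j(z)]$. By convexity, $e^{2\Omega_j}\le\sum_ie^{-\beta(j-i)/2d}e^{C\xi_i}$. So it suffices to prove the bound for $\E^x[e^{C\xi_i};E_j(z)]$, with a loss that is polynomial in $j-i$.

This is trivial for $i\le j/2+1$. For larger $i$, the event $E_j(z)$ implies that $\tau_x>i-1$ and $B_{i-1}(x)\le\ell(i-1)-K+z+\Delta$, where
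\[
\Delta=C\log(3+j-i)+|B_{j-1}(x)-B_{i-1}(x)| .
\]
The pair $(\xi_i,\Delta)$ is independent of $\cF_{i-1}$. By (\ref{first}), the expectation is at most
\[
C(1+K)j^{-3/2}\,\E^x\big[e^{C\xi_i}(1+z+\Delta)^2\big]\le C(1+K)(1+z)^2(1+j-i)\,j^{-3/2}.
\]
This proves (\ref{decouple}).

Suppose that the barrier is first reached during $(j-1,j]$. By (\ref{osc}), $E_j(2+\Omega_j)$ then occurs at some point $x$ of an $r_j$-net of $\Lambda$ with at most $Ce^j$ points. For each such $x$, (\ref{decouple}) gives
\[
\P\big(E_j(2+\Omega_j)\big)=\E^x\big[e^{B_{j}(x)-j};E_j(2+\Omega_j)\big]\le C(1+K)e^{\ell(j)-K-j}j^{-3/2}.
\]
Here we used $B_j(x)\le\ell(j)-K+4+2\Omega_j$ on this event, and the fact that the proof of (\ref{decouple}) is unchanged with $e^{2\Omega_j}$ in place of $e^{\Omega_j}$. We sum over the net and over $j$, and add $\P(\sup X_0\ge K)\le Ce^{-K}$. This gives the bound on $\P(\cG_K^c)$ and completes the proof of Lemma~\ref{lem:bar}.

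\subsubsection*{The flat barrier}

To prove Lemma~\ref{lem:Z}, take $\ell=0$ and $a=0$. We have
\[
\E[W_s(\Lambda);\cG_K]\le\int\P^x(\tau_x>s)\,dx\le\frac{C_K}{\sqrt s}.
\]
With $V=z$, (\ref{second}) gives $\E[(D_s(f)-D_{s'}(f))^2;\cG_K]\le C_K/\sqrt{s'}$ for $s\ge s'$. On $\cG_K$, the negative part of $D_s$ is at most $KW_s$.

The stopped martingale associated with $V=z+K$ and $f=1$ is $\int(B_s+K)\one(\tau_x>s)\,dW_s$. It is bounded in $L^2$, so $|D_s|(\Lambda)$ is tight. For large $K$ its mean is bounded below. At time $\sqrt t$ it is at most $Z^\circ(\Lambda)+KW_{\sqrt t}(\Lambda)$. The last assertion of the lemma follows from the Paley--Zygmund inequality.\qed

\subsection{The proof of Lemma~\ref{lem:local}}\label{sec:local}

We show that $M(N_x)$ is essentially determined by the field during a bounded time around the descent of $L(x)$ to a bounded level. There are four parameters, $\mathbf R=(R,R_1,R_2,R')$, with $R_2>R_1$ and $R'\ge2R$. Each is large compared with the preceding ones, and $t\to\infty$ first. In this proof $C$ does not depend on $\mathbf R$, and all estimates are uniform in $\lambda\in[0,1]$.

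Let $\theta'\le\theta$ be the first times after $s_1$ at which $L_s(x)\le R'$ and $L_s(x)\le R$, respectively. Put $\omega_s=L_s(x)\one(\zeta_x>s)$, which is a martingale under $\P^x$. Then
\[
\Gamma(\lambda)=\int f(x)\,\E^x\big[\omega_{s_2}\big(e^{i\lambda M(f\one_{N_x})}-1\big)\,\big|\,\cF_{s_1}\big]\,\nu_{s_1}(dx).
\]
Errors will be measured with
\[
\Q(\cdot)=\Big\|\int\P^x\big(\,\cdot\,,\ \theta'\le s_2\,\big|\,\cF_{s_1}\big)\,\nu_{s_1}(dx)\Big\| .
\]
By (\ref{dens}), $\Q$ has total mass at most $C$ for large $t$.

\subsubsection*{Step 1: restriction to an annulus}

Let $E_s\subset\Lambda$ be $\cF_s$-measurable. If $|x-y|\ge r_s$, then $\E[M(x)M(y)|\cF_s]=M_s(x)M_s(y)$. Also $e^{-s}M_s(x)^2dx=L_s^2e^{-L_s}\nu_s(dx)$. The Cauchy--Schwarz inequality and (\ref{dens}) therefore give
\begin{equation}\label{pair}
\Big\|\int_{E_s}M\big(\{y:r_s\le|y-x|<r_{s-1}\}\big)\,M(dx)\Big\|\le\frac C{\sqrt\sigma}\,\Big\|\int_{E_s}L_s^2e^{-L_s}d\nu_s\Big\|^{1/2}.
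\end{equation}
In the same way, the pairs with $|x-y|<r_{s_2-1}$ contribute $O(1/\sigma)$. Taking $E_s=\Lambda$ and integrating (\ref{pair}) over $s\in[s_1,s_2]$ proves that $\|\Pi\|\le C$.

Now let $A=\{y:r_{\theta+R_1}\le|y-x|<r_{\theta-1}\}$ if $\theta\le s_2$, and $A=\emptyset$ otherwise. The pairs with $y\in N_x\setminus A$ are counted by taking $E_s=\{\theta>s\}\cup\{\theta<s-R_1\}$. On the first set, $L_s>R$. For the second, we use the Markov property at $\theta$: a Brownian motion started at $z\le R$ and killed at $0$ satisfies $\E[L_r^2e^{-L_r}]\le CRr^{-3/2}$. Hence
\[
\int_{s_1}^{s_2}\Big\|\int_{E_s}L_s^2e^{-L_s}d\nu_s\Big\|\,ds\le C\big(e^{-R/2}+RR_1^{-1/2}\big).
\]
By (\ref{pair}) and the Cauchy--Schwarz inequality in $s$, replacing $N_x$ by $N_x\cap A$ changes $\Gamma$, in norm, by at most
\begin{equation}\label{e1}
C\big(e^{-R/2}+RR_1^{-1/2}\big)^{1/2}+o(1).
\end{equation}

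\subsubsection*{Step 2: a typical descent}

The integrand now vanishes unless $\theta\le s_2$. By optional stopping, an event $E\in\cF_\theta$ contributes at most $CR\,\Q(E)$. We keep only the points $x$ at distance at least $r_{s_1}$ from $\partial\Lambda$ for which
\begin{equation}\label{typical}
s_1+\sqrt\sigma\le\theta'\le s_2-\sqrt\sigma,\qquad R'\le\theta-\theta'\le R'^3 .
\end{equation}
By (\ref{dens}), the conditions on $x$ and on $\theta'$ fail on a set of $\Q$-measure $o(1)$. The last condition concerns the time a Brownian motion takes to descend from $R'$ to $R$, and it fails with probability at most $CR'^{-1/2}$. The error is thus at most
\begin{equation}\label{e2}
CRR'^{-1/2}+o(1).
\end{equation}
From now on $A\subset N_x$.

\subsubsection*{Step 3: cutting off the future}

Let $\hat\theta=\theta'+\lceil\theta-\theta'\rceil+R_2$, which is less than $s_2$ for large $t$. After time $\theta+R_1$ we have $q_s(x,y)=0$ for all $y\in A$. So, under $\P^x$ and given $\cF_{\theta+R_1}$, the field on $A$ evolves as it does under $\P$, independently of the field at $x$. The bracket bound in the proof of (\ref{second}) gives
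\[
\E^x\big[\big((M_{s_2}-M_{\hat\theta})(f\one_A)\big)^2\,\big|\,\cF_{\theta+R_1}\big]\le\frac{CM_{\theta+R_1}(A)}{\sqrt{R_2-R_1}}\le\frac{Ce^{R_1}}{\sqrt{R_2-R_1}} .
\]
We used that $M_s(x)\le e^s$ and $|A|\le Ce^{-\theta}$. For the same reason $M_{\hat\theta}(A)\le Ce^{R_2}$. Since $f$ is uniformly continuous, we may replace $M(f\one_A)$ by $f(x)M_{\hat\theta}(A)$, with an error at most
\begin{equation}\label{e3}
CRe^{R_1/2}(R_2-R_1)^{-1/4}+o(1).
\end{equation}
The weight $\omega_{s_2}$ may then be replaced by $\omega_{\hat\theta}$ without error.

\subsubsection*{Step 4: forgetting the past}

Restart the field from flat data at time $\theta'$. That is, put $\tilde L_s(y)=R'+L_s(y)-L_{\theta'}(y)$ and
\[
\tilde M=\int_A\tilde L_{\hat\theta}\,e^{\hat\theta-\tilde L_{\hat\theta}}\,\one\Big(\min_{[\theta',\hat\theta]}\tilde L>0\Big)\,dy .
\]
If $\lceil\theta'\rceil=j$, then on $\cG$ the event $E_j(C+R'+\Omega_j)$ occurs for the barrier $\ell_1-K_0$. We sum (\ref{decouple}) over the $O(\sigma)$ possible values of $j$, and use $e^a\sigma t^{-3/2}=1$. This shows that, under (\ref{typical}), the event $\{\Omega_{\lceil\theta'\rceil}>R'\}$ has $\Q$-measure at most $CR'^2e^{-R'}$. This event belongs to $\cF_\theta$.

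Off this event, (\ref{osc}) and (\ref{typical}) give
\[
|L_s(y)-L_s(x)|\le\eta:=R'e^{-\beta(R'-2)/2d}\qquad\text{for }s\le\theta',\ y\in A .
\]
So no point of $A$ is killed before $\theta'$, and $|L-\tilde L|\le\eta$ on $A$ afterwards. Therefore
\[
|M_{\hat\theta}(A)-\tilde M|\le Ce^{R_2}\eta+\Xi,\qquad\Xi=e^{\hat\theta}\int_A\one\Big(\big|\min_{[\theta',\hat\theta]}\tilde L(y)\big|\le\eta\Big)dy\le Ce^{R_2}.
\]
To bound $\Xi$, condition on $\cF_{\theta'}$ and sum over the values $j\le R'^3+1$ of $\lceil\theta-\theta'\rceil$. For a given $j$, the set $A$ lies in the ball of radius $r_{\theta'+j-2}$ around $x$. For $y$ in that ball, (A2) shows that the drift of $\tilde L(y)$ on $[\theta',\theta'+j+R_2]$ has $L^2$ norm at most $C(R_2)$. The minimum of a driftless Brownian motion over this interval has a bounded density. By Girsanov's theorem and the Cauchy--Schwarz inequality, the indicator has mean at most $C(R_2)\sqrt\eta$.

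Thus, on (\ref{typical}), $\Xi$ has conditional mean at most $C(R_2)R'^3\sqrt\eta$. The weight $\omega_{\hat\theta}$ has second moment at most $C(R,R_2)$. Replacing $M_{\hat\theta}(A)$ by $\tilde M$ therefore costs at most
\begin{equation}\label{e4}
C\cdot C(R,R_2)\,e^{-cR'},
\end{equation}
where $C(R,R_2)$ and $c$ depend on the field only through $d$, $C_0$ and $\beta$.

\subsubsection*{Step 5: the limit}

By the strong Markov property, the quantity
\begin{equation}\label{chiR}
\E^x\big[\omega_{\hat\theta}\,(e^{i\mu\tilde M}-1);\ R'\le\theta-\theta'\le R'^3\,\big|\,\cF_{\theta'}\big]
\end{equation}
is a deterministic function of $(\theta',x,\mu)$. For the $\star$-scale invariant field it depends on $\mu$ alone, and we call it $\chi_{\mathbf R}(\mu)$. It does not involve $K$, $\sigma$ or the window. We claim that for any admissible field, (\ref{chiR}) converges to $\chi_{\mathbf R}(\mu)$, uniformly for bounded $\mu$ and for $\theta'$ and $x$ as in Step 2.

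Take any sequence of such $(\theta',x)$. Shift time by $\theta'$, and write $y=x+e^{-\theta'/d}y'$. On a lattice, we round $y$ to the nearest site; the rescaled mesh tends to zero because $T-\theta'\ge\sqrt\sigma$. By (A3), the paths of $\tilde L$ at finitely many points $y'$ converge in law, on bounded time intervals, to those of the $\star$-scale invariant field.

Now $\tilde M$ is the integral, over a fixed bounded set of $y'$, of a bounded functional of the paths at $0$ and $y'$. This functional is almost surely continuous under the limit law, and so are $\theta$ and $\omega_{\hat\theta}$. Replacing the integral by an average over $p$ independent uniform points produces an $L^2$ error $O(p^{-1/2})$, uniformly in $t$. This gives joint convergence in law. Since $\omega_{\hat\theta}$ is bounded in $L^2$, the claim follows.

By (\ref{dens}), the measure $\P^x(s_1+\sqrt\sigma\le\theta'\le s_2-\sqrt\sigma\,|\,\cF_{s_1})\,\nu_{s_1}(dx)$ differs from $\cJ$ by a measure whose total variation has norm $o(1)$. Collecting (\ref{e1}), (\ref{e2}), (\ref{e3}) and (\ref{e4}), we obtain
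\begin{equation}\label{final}
\limsup_{t\to\infty}\ \sup_{0\le\lambda\le1}\big\|\Gamma(\lambda)-\cJ\big(f\chi_{\mathbf R}(\lambda f)\big)\big\|\le C\eps(\mathbf R).
\end{equation}
Here $\eps(\mathbf R)\to0$ along a sequence of parameters that depends only on $d$, $C_0$ and $\beta$.

Apply (\ref{final}) to the $\star$-scale invariant field and to constant $f$. By (\ref{Jlim}) and Lemma~\ref{lem:Z}, $\liminf\|\cJ(\Lambda)\|>0$ when $K_0$ is large. Hence $\chi_{\mathbf R}$ is locally uniformly Cauchy along this sequence. Let $\chi$ be its limit. Then (\ref{final}) gives the convergence stated in the lemma.

Finally, $i\int_0^\lambda\chi_{\mathbf R}$ is the integral of $(e^{i\lambda\tilde M}-1-i\lambda\tilde M)/\tilde M$ against a finite positive measure, and $\tilde M\ge0$. So it is the exponent of an infinitely divisible law without negative jumps. This property passes to locally uniform limits.\qed

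\section{Branching Brownian motion}\label{sec:bbm}

For BBM we take $f=1$. With $z_k=2s-x_k(s)-a$, we have $\av V_s=\sum_kV(s,z_k)e^{-z_k}$.

We first check Lemma~\ref{lem:bar}. The many-to-one formula gives (\ref{first}), with a sum over particles on the left. It also bounds the expected number of particles stopped at the barrier by
\[
\sum_je^{\ell(j)-K}\,\P(j-1<\tau\le j)\le C(1+K)e^{-K},
\]
where $\tau$ is the hitting time for a single Brownian motion, and we used (\ref{first}). The predictable bracket of the stopped martingale grows at the rate $\sum_k(2(V-V_z)^2+V^2)e^{-2z_k}$, which gives (\ref{second}). Thus Lemmas~\ref{lem:bar} and~\ref{lem:Z} hold. The arguments of Sections~\ref{sec:main} and~\ref{sec:lin} then apply once we prove (\ref{goal}), with $\kappa=k_0$.

We adapt the short argument of \cite[Section 2]{MP1}. The tail asymptotics of \cite{BBS} imply, as explained in \cite[Section 1.1]{MP1}, that for some $\kappa$
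\begin{equation}\label{Zchar}
\E e^{i\lambda Z}=\exp\big(\Psi(\lambda)+o(\lambda)\big)\qquad\text{as }\lambda\to0 .
\end{equation}
The same asymptotics give $\log\E e^{-\lambda Z}=\lambda\log\lambda-\kappa\lambda+o(\lambda)$. Since $1-\E\exp(-Ze^{-y})$ is the minimal wave \cite{LS}, we have $\kappa=k_0$.

Call a particle \emph{low} if its ancestor at time $s_1$ has $z\le A\sqrt\sigma$, and \emph{high} otherwise. Given $\cF_{s_1}$, the expected number of high particles that reach $z=0$ in the window is $\av{H}^{\rm hi}_{s_1}$. Stop them there. The conditional variance of the increment of $S^{\rm hi}$ is then at most $C\av\Theta_{s_1}^{\rm hi}$. Here $\Theta(z)$ is the expected integral of $e^{-z_r/2}$, over a time $s_2-s_1$, along a Brownian motion $z_r$ started at $z$ and killed at $0$. Splitting at the hitting time of $z/2$ gives $\Theta(z)\le C\sigma e^{-z/4}+CH(z/2)$. By (\ref{W1}), both $\av H_{s_1}^{\rm hi}$ and the increment of $S^{\rm hi}$ vanish in probability as $t\to\infty$ and then $A\to\infty$.

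Now fix $A$, and let $s$ be $s_1$ or $s_2$. By (\ref{W1}) and the martingale property, $\av1_s^{\rm lo}$ is tight. By (\ref{W1}) again, $\min_kz_k\to\infty$ in probability. The contribution of the low particles to $e^aZ$ is $e^aZ^{\rm lo}=\sum e^{-z_k}Z_k$, where the $Z_k$ are independent copies of $Z$, independent of $\cF_s$. So (\ref{Zchar}) and (\ref{scaling}) give
\[
\E\big[e^{i\lambda(e^aZ^{\rm lo}-S_s^{\rm lo})}\,\big|\,\cF_s\big]=\exp\big(\Psi(\lambda)\av1_s^{\rm lo}\big)+o(1).
\]
The proof of the first claim of Lemma~\ref{lem:flux} applies to the low particles alone, so $\av1^{\rm lo}_{s_2}=\av{1-H}^{\rm lo}_{s_1}+o(1)$. Comparing the last display at $s_1$ and $s_2$ by the tower property, we obtain
\[
\E_1\big[e^{i\lambda(S_{s_2}^{\rm lo}-S_{s_1}^{\rm lo})}\big]=\exp\big(\Psi(\lambda)\av H_{s_1}^{\rm lo}\big)+o(1).
\]
Letting $A\to\infty$ and using Lemma~\ref{lem:flux} proves (\ref{goal}).\qed

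\appendix
\section{Admissibility of the examples}

\begin{lemma}\label{lem:dgff}
Let $\Lambda=[2\delta,1-2\delta]^2$. There is an admissible field on $\Lambda\cap N^{-1}\Z^2$, with $T=t=2\log N+c_\delta+O(N^{-2})$, such that $X_t(x)=\sqrt{2\pi}\,h^N_{Nx}+2(t-2\log N)$ in law.
\end{lemma}

\noindent{\bf Proof.} We use the finite range decomposition of Bauerschmidt \cite{Ba}. Let $\varphi\ge0$ be an even Schwartz function whose Fourier transform is supported in $[-1,1]$, with $\int_0^\infty r\varphi(r)\,dr=4\pi$. For $\lambda=1-\cos\vartheta$, put
\[
P_r(\lambda)=\sum_{j\in\Z}\varphi\big(r(\vartheta-2\pi j)\big).
\]
By Poisson summation, $P_r$ is a polynomial of degree at most $r$, and it is non-negative on $[0,2]$. Moreover,
\[
\int_0^\infty rP_r(\lambda)\,dr=4\pi\sum_j(\vartheta-2\pi j)^{-2}=\frac{2\pi}\lambda .
\]
Let $\mathcal L$ be the identity minus the transition operator of simple random walk on $\Z^2$, and let $\mathcal L_N$ be its Dirichlet version in the square. Then $\sqrt{2\pi}\,h^N$ has covariance $\int_0^\infty rP_r(\mathcal L_N)\,dr$. For $r\le\delta N$, the kernels of $P_r(\mathcal L_N)$ and $P_r(\mathcal L)$ agree on $N\Lambda$.

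Put $C_r(x)=r^2P_r(\mathcal L)(0,x)$, which vanishes for $|x|>r$. At the Fourier mode $\xi\in[-\pi,\pi]^2$ we have $\vartheta\asymp|\xi|$ and $\vartheta=|\xi|/\sqrt2+O(|\xi|^3)$. Hence, for $r\ge1$,
\[
C_r(x)=\int_{\R^2}\varphi(|\xi|/\sqrt2)\,e^{i\xi\cdot x/r}\frac{d\xi}{4\pi^2}+O(r^{-2}),\qquad C_r(0)-C_r(x)\le C\frac{|x|^2}{r^2}.
\]
In particular $C_r(0)=4+O(r^{-2})$, and $C_r(0)$ is positive and continuous in $r$. For $r<1$ we have $C_r(x)=cr\one(x=0)$. It follows that
\[
\mathsf v(r):=\frac12\int_0^rC_{r'}(0)\frac{dr'}{r'}=2\log r+c+O(r^{-2})\qquad\text{as }r\to\infty .
\]
Set $t=\mathsf v(\delta N)$, and set $q_s(x,y)=C_r(N(x-y))/C_r(0)$, where $\mathsf v(r)=t-s$. Then $1+r\asymp Ne^{-s/2}$, and $r\sim\delta Ne^{-s/2}$ as $t-s\to\infty$. This gives (A1), (A3) and the first part of (A2).

Let $X_0$ have mean $2(t-2\log N)$ and covariance $\int_{\delta N}^\infty rP_r(\mathcal L_N)\,dr$. Its variance is bounded, because $2\pi\Var h^N_x\le4\log N+C$. By monotonicity of the effective resistance, the variance of an increment of $h^N$ is at most its value on $\Z^2$. Subtracting the common part $r\le\delta N$, we get
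\[
\E(X_0(x)-X_0(y))^2\le2\int_{\delta N}^\infty\big(C_r(0)-C_r(N(x-y))\big)\frac{dr}r\le C|x-y|^2 .\tag*{$\Box$}
\]

\begin{lemma}\label{lem:moll}
Let $X$ be a fixed admissible field on a neighborhood of $\Lambda$, with $T=\infty$ and translation invariant kernels. There is an admissible field $X^\eps$ on $\Lambda$, with the same seed and with $T=t=t_\eps+O(1)$, such that $X_0^\eps=X_0*\varrho_\eps$ and $X^\eps_t=X_\infty*\varrho_\eps$. For each fixed $u\in(0,1)$ there is $c>0$ such that $\sup_\Lambda|X^\eps_{t-tu}-X_{t-tu}|\le e^{-ct}$ with probability tending to one.
\end{lemma}

\noindent{\bf Proof.} The kernels $q_s^\eps$ of $X_s*\varrho_\eps$ have range at most $r_s+C\eps$. They satisfy $|q_s^\eps-q_s|\le Ce^{-c(t_\eps-s)}$ and $q_s^\eps(x,x)-q_s^\eps(x,y)\le1-q_s(x,y)$. Choose $s_\eps=t_\eps-C$ so that $q_s^\eps(x,x)\ge1/2$ for $s\le s_\eps+1$. Up to time $s_\eps$ we use the field $X_s*\varrho_\eps$, run with the clock $\int_0^sq_{s'}^\eps(x,x)\,ds'=s+O(e^{-c(t_\eps-s)})$.

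The remainder $(X_\infty-X_{s_\eps})*\varrho_\eps$ is stationary and has range $C\eps$. Its covariance is the convolution of $\varrho_\eps*\varrho_\eps(-\cdot)$ with a kernel of $L^1$ norm $O(\eps^d)$. So its variance lies between $1$ and $C$, and its increments have variance at most $C|x-y|^2/\eps^2$. We realize it as the increment over a last time interval of length of order one, on which the kernel is constant in $s$. Conditions (A1)--(A3) follow.

The difference $X^\eps_{t-tu}-X_{t-tu}$ has variance at most $Ce^{-cut}$. The last assertion follows from (A2) and Dudley's entropy bound.\qed

\end{document}
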